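\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\supp}{supp}

\title{Hashing embeddings of arbitrary sets:\\ a sharp sparse Gordon theorem, with applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gordon's theorem controls the distortion of a set $T\subseteq\R^n$ under a Gaussian sketch by the Gaussian width of $T$. Bourgain, Dirksen and Nelson (2015) asked for its counterpart for $s$-hashing matrices, which have $m$ rows and $s$ nonzeros per column. Their sufficient condition for accuracy $\eps$ loses several logarithmic factors in $m$ and a factor $1/\eps$ in $s$. We first remove both losses and prove a converse. For every $T$, the distortion of inner products, within $T$ and against one further vector, equals $\lambda+\kappa^2$ up to absolute constant factors and an additive $\mathcal O(s^{-1}\log^{10}n+m^{-1/2}\log n)$. Like the Gaussian width, $\lambda$ and $\kappa$ are defined by expected suprema of linear forms over $T$. We then estimate these widths, and obtain sparse sketches with the Gaussian order of rows for unions of subspaces, $l_1$-constrained least squares and low-rank matrices.
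\end{abstract}

\section{Introduction}

Sketching replaces vectors in $\R^n$ by their images under a random matrix $S\in\R^{m\times n}$ with $m\ll n$. Usually only a given subset $T$ of the unit ball has to be preserved. It may come from a point cloud, a column space, a family of sparse or low-rank signals, or the tangent cone of a constraint set. The basic requirement is
\begin{equation}\label{eq:goal}
\E\sup_{x\in T}\big|\|Sx\|_2^2-\|x\|_2^2\big|\le\eps .
\end{equation}

For Gaussian matrices one theorem covers all these cases. Let $w(T)=\E\sup_{x\in T}|\ip Gx|$, where $G$ is a standard Gaussian vector. Then $\mathcal O((w(T)^2+1)/\eps^2)$ rows suffice \cite{Gordon}. A Gaussian matrix costs $m$ operations per nonzero of the input, whereas an $s$-hashing matrix costs $s$. However, two sets of equal Gaussian width can need very different values of $s$. Bourgain, Dirksen and Nelson \cite{BDN} therefore asked which relation between $m$, $s$ and the geometry of $T$ makes an $s$-hashing matrix an embedding of $T$. This paper answers their question up to absolute constants, once $\eps s$ and $\eps^2m$ exceed fixed powers of $\log n$.

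\paragraph{Existing literature: hashing finite sets and subspaces}
For $N$ vectors, $m=\mathcal O(\eps^{-2}\log N)$ and $s=\mathcal O(\eps^{-1}\log N)$ suffice \cite{KN}. For $d$-dimensional subspaces, Nelson and Nguyen \cite{NN} conjectured that $m=\mathcal O(d/\eps^2)$ and $s=\mathcal O(\eps^{-1}\log d)$ suffice. Cartis, Fiala and Shao \cite{CFS} proved that $m=\mathcal O(d)$ is enough for subspaces of low coherence, even when $s=1$. The optimal dimension for all subspaces was reached in \cite{CDDR}, and nearly optimal sparsity in \cite{CDD}; see also \cite{Tropp,Tikh}. A proof of the conjecture was recently given by Heidary \cite{Heidary}. Most of this progress rests on spectral methods, which are not available when the supremum in \eqref{eq:goal} is not an operator norm.

\paragraph{Existing literature: sketching general sets}
General sets can be embedded through restricted isometries \cite{ORS}, or through universality for fairly dense matrices with independent entries \cite{OT}. Neither route gives a sparsity adapted to $T$. To our knowledge, the best result of that kind is still the main theorem of \cite{BDN}. It introduces a parameter $\kappa_{\rm BDN}(T)$, built from moments of the widths of random coordinate projections of $T$, and proves \eqref{eq:goal} when
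\begin{equation}\label{eq:bdn}
m\ge \operatorname{polylog}(n)\,\frac{w(T)^2+1}{\eps^2},\qquad
s\ge\frac{\operatorname{polylog}(n)}{\eps^2},\qquad
\kappa_{\rm BDN}(T)\le\frac{\eps}{\operatorname{polylog}(n)} .
\end{equation}
The logarithmic losses and the quadratic dependence of $s$ on $1/\eps$ are left there as open problems.

\paragraph{Summary of contributions}
Throughout, $s\le m\le n$, the set $T$ is a nonempty subset of the Euclidean unit ball, and
\begin{equation}\label{eq:eta}
L=\log(8n),\qquad s\ge L^{10},\qquad \eta=\max\{L^{10}/s,\;L/\sqrt m\}\le1 .
\end{equation}
\begin{itemize}
\item We define two sparse widths $\lambda\le\kappa$ of $T$ (Definition \ref{def:width}), and show that an $s$-hashing matrix distorts inner products by $\mathcal O(\lambda+\kappa^2+\eta)$; see Theorem \ref{thm:upper}. No logarithm multiplies either width.
\item We prove the matching lower bound for every $T$; see Theorem \ref{thm:lower}. So for $s\ge L^{10}/\eps$ and $m\ge L^2/\eps^2$, the inner product distortion is $\mathcal O(\eps)$ \emph{if and only if} $\lambda+\kappa^2=\mathcal O(\eps)$.
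\item We bound the widths of several families; see Theorem \ref{thm:apps}. For example, the $d\times d$ matrices of rank $r$ are embedded with $m=\mathcal O(rd/\eps^2)$ and $s=\mathcal O((rL^2+L^{10})/\eps)$.
\end{itemize}
The theorems do not describe distortions below $\eta$, and the exponent $10$ has not been optimised. In particular, \cite{KN,Heidary} have better logarithmic factors in $s$ for small finite sets and for a single subspace. If only lengths are to be preserved, our bounds locate the distortion between $\kappa^2$ and $\lambda+\kappa^2$.

The proof develops the main idea of \cite{CFS}. On vectors with small entries, a hashing matrix has Gaussian tails down to the exponentially small probabilities that a net requires, so no logarithm is lost. Moreover, $s$ nonzeros per column act like a division of the entries by $\sqrt s$. In \cite{CFS} small entries are a hypothesis on the input. Here we produce them, by writing each point of $T$ as a sum of links whose entries shrink as the number of possible links grows. We also use generic chaining \cite{Tal}, and we stop the chain separately in each row, as in adaptive truncation \cite{Oss} and in the separation of large coordinates in \cite{MP}. Uniform control of rearranged coordinates appears in \cite{BM}, and a level-set approach to sparse subspace embeddings in \cite{Tikh}. The reduction of a bilinear supremum to linear ones is modelled on Chevet's inequality \cite{Chevet}. The step that avoids paying for a width at every level of the chain is Lemma \ref{lem:layers}.

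\paragraph{Structure of the paper}
Section 2 collects definitions and tools. Section 3 proves the upper bound and Section 4 the lower bound. Section 5 treats particular sets and constrained least squares. Routine proofs are in the appendix.

We write $a\lesssim b$ for $a\le Cb$, where $C$, like $c$, denotes a positive absolute constant that may change from line to line. We put $[m]=\{1,\dots,m\}$. Absolute values, inequalities and products with indicators act on vectors coordinatewise. By continuity and monotone convergence, it is enough to prove Theorems \ref{thm:upper} and \ref{thm:lower} for finite $T$.

\section{Technical Background}

\subsection{Distortion of a set}

\begin{definition}\label{def:dist}
For a random $S\in\R^{m\times n}$, the length distortion $Z(T)$ is the left side of \eqref{eq:goal}. The inner product distortion is
\[
D(T)=\sup_{\|z\|_2\le1}\ \E\sup_{x\in T,\ x'\in T\cup\{z\}}\big|\ip{Sx}{Sx'}-\ip x{x'}\big| .
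\]
\end{definition}

Clearly $Z(T)\le D(T)$. The vector $z$ is arbitrary, but it is chosen before $S$. In least squares problems it is the normalised residual (see Section 5).

\subsection{Sparse matrix distributions}

\begin{definition}
An $s$-hashing matrix $S\in\R^{m\times n}$ has independent columns. Each has a uniformly random support of size $s$, on which its entries are $\pm1/\sqrt s$ with independent uniform signs. A Bernoulli matrix has independent entries, equal to $\pm1/\sqrt s$ with probability $s/(2m)$ each and to zero otherwise.
\end{definition}

From now on $S,S'$ are $s$-hashing matrices and $A,B$ are Bernoulli matrices, all independent and of size $m\times n$. Note that $\E(Ax)_j^2=\|x\|_2^2/m$ and $\|A\|_F\le n$. The four lemmas of this section are proved in the appendix.

\begin{lemma}\label{lem:compare}
If $F$ is a seminorm on $\R^{m\times n}$ with $F\le f\|\cdot\|_F$, then $\E F(S)\le2\,\E F(B)$ and $\E F(B)\le2\,\E F(S)+fn^{-10}$.
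\end{lemma}

\begin{lemma}\label{lem:decouple}
For bounded sets $T,T'$, with both suprema over $x\in T$ and $x'\in T'$,
\[
\E\sup|\ip{Sx}{Sx'}-\ip x{x'}|\le16\,\E\sup|\ip{Ax}{Bx'}| .
\]
\end{lemma}

\subsection{Sparse widths}

\begin{definition}\label{def:width}
For $y\in\R^m$ let $g(y)=\E\sup_{x\in T}|\ip{B^Ty}{x}|$. The sparse widths of $T$ are
\[
\kappa=\sup_{\|y\|_2\le1}g(y),\qquad \lambda=\sup_{\|z\|_2\le1}\E\,g(Az).
\]
\end{definition}

The vector $B^Ty$ has independent, identically distributed coordinates, so $g(y)$ is a mean width of $T$. The function $g$ is a \emph{symmetric} seminorm, that is, one invariant under permutations and sign changes. Hence $|y|\le|y'|$ implies $g(y)\le g(y')$. Also $g(y)\le\kappa\|y\|_2$, and so $\lambda\le\kappa$. If $A,B$ were Gaussian, both widths would have order $w(T)/\sqrt m$. The width $\kappa$ is a first-moment relative of $\kappa_{\rm BDN}$.

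For $x\in\R^n$ and $0<t<1$, let $Q_x(t)=\inf\{a\ge0:\P(|(Ax)_1|>a)\le t\}$.

\begin{lemma}\label{lem:width}
(i) $w(T)\lesssim\lambda\sqrt m+1$.

(ii) If $f$ is a symmetric seminorm on $\R^m$ and $M\ge2$ is an integer, then the vector $p$ with entries $p_q=Q_x(q/(Mm))$, $q\in[m]$, satisfies $f(p)\le2M\,\E f(Ax)$.
\end{lemma}

\subsection{Concentration on vectors with small entries}

We use the principle of \cite{CFS} in the following form. The entry bound $\tau$ occurs only through $\tau/\sqrt s$.

\begin{lemma}\label{lem:conc}
Let $V$ be a finite set of vectors with $\|x\|_2\le r$ and $\|x\|_\infty\le\tau$. Let $\Phi(\xi)=\E'\max_{x\in V}(c_x+\ip\xi x)$, where $\E'$ averages over integrable random offsets $c_x$. For $v\in\R^m$ put $\gamma=\E\max_{x\in V}\ip v{Bx}$ and $U=\tau\|v\|_\infty/\sqrt s$. For $t\ge2$, with probability at least $1-e^{-t}$,
\[
\Phi(B^Tv)-\E\Phi(B^Tv)\lesssim r\|v\|_2\sqrt{t/m}+\sqrt{tU\gamma}+tU .
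\]
\end{lemma}

For a single vector we have $\gamma=0$, and this is Bernstein's inequality: with probability at least $1-2e^{-t}$,
\begin{equation}\label{eq:bern}
|\ip v{Bx}|\lesssim\|x\|_2\|v\|_2\sqrt{t/m}+t\|x\|_\infty\|v\|_\infty/\sqrt s .
\end{equation}

\section{Hashing sketching of an arbitrary set}

\begin{theorem}\label{thm:upper}
Assume \eqref{eq:eta}. For every $T$ in the unit ball, an $s$-hashing matrix satisfies
\[
D(T)\lesssim\lambda+\kappa^2+\eta .
\]
\end{theorem}

The proof needs five lemmas. In all of them $T$ is finite, $\eta\le\eps\le1$, $\lambda\le\eps$ and $\kappa^2\le\eps$. By Lemma \ref{lem:width}(i) and \eqref{eq:eta},
\begin{equation}\label{eq:standing}
w(T)+L\lesssim\eps\sqrt m,\qquad L^5/\sqrt s\le\sqrt\eps .
\end{equation}
Let $K$ be the integer with $L^2\le m2^{-K}<2L^2$, and set
\[
N_k=m2^{k-K},\qquad \tau_k=2^{-k/2},\qquad h_k=K-k+1 .
\]
Then $1\le K\le2L$, $N_K=m$ and $L^2\le N_k\tau_k^2\le2L^2$. Sums over $k$ run from $1$ to $K$ unless stated otherwise.

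\subsection{Links with small entries}

\begin{lemma}\label{lem:chain}
There are successively finer partitions $\mathcal P_0=\{T\},\mathcal P_1,\dots,\mathcal P_K$ of $T$ with $\log|\mathcal P_k|\lesssim N_k$, and maps $\pi_k:T\to\R^n$ and $r_k:T\to[0,2]$ that are constant on the cells of $\mathcal P_k$, with the following properties. We have $\pi_0=0$ and $r_0\ge r_1\ge\cdots$. For all $x\in T$, the residuals $R_kx=x-\pi_kx$ satisfy $\|R_kx\|_2\le r_k(x)$ and $\|R_kx\|_\infty\le\tau_k$, and
\begin{equation}\label{eq:chain}
\sum_k r_{k-1}(x)\sqrt{N_k/m}\lesssim\eps,\qquad
\sum_k r_{k-1}(x)\sqrt{h_kN_k/m}\lesssim\sqrt\eps .
\end{equation}
\end{lemma}

\begin{proof}
The majorising measure theorem \cite{Tal} gives successively finer partitions $\mathcal Q_l$ of $T$ with $|\mathcal Q_l|\le2^{2^l}$ and $\sum_l2^{l/2}\operatorname{diam}\mathcal Q_l(x)\lesssim w(T)$ for all $x$. Here $\mathcal Q_l(x)$ is the cell containing $x$.

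Put $l_0=\lceil\log_2N_0\rceil$ and $r_0=2$. For $k\ge1$, let $r_k(x)$ be the diameter of $\mathcal Q_{k+l_0}(x)$, and let $t$ be a fixed point of that cell. Define $\pi_kx$ as $t$ plus the vector obtained by rounding each entry of $x-t$ towards zero to a multiple of $\tau_k$. Both bounds on $R_kx$ follow.

The rounded vector is $\tau_k$ times an integer vector whose squared $l_2$ norm, and hence whose $l_1$ norm, is at most $4\cdot2^k$. It therefore has at most $(2n+1)^{4\cdot2^k}\le e^{CN_k}$ possible values. Let $\mathcal P_k$ be the partition generated by $\mathcal Q_{k+l_0}$ and $\pi_1,\dots,\pi_k$. The first sum in \eqref{eq:chain} is $\lesssim(w(T)+L)/\sqrt m\lesssim\eps$. The second bound follows by Cauchy--Schwarz, because $\sum_kh_k\sqrt{N_k/m}\lesssim1$.
\end{proof}

The \emph{links} $\Delta_kx=\pi_kx-\pi_{k-1}x=R_{k-1}x-R_kx$ are constant on the cells of $\mathcal P_k$. They satisfy $\|\Delta_kx\|_2\le2r_{k-1}(x)$ and $\|\Delta_kx\|_\infty\le2\tau_{k-1}$.

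\subsection{A union bound in layers}

A separate union bound for each term in the next lemma would give $\sum_kg(v_k)$. Exposing the rows one layer at a time gives $g(\sum_kv_k)$ instead.

\begin{lemma}\label{lem:layers}
Let $N_k\le H_k\le h_kN_k$ and $0<\beta\lesssim1$. Let $\mathcal V$ be a fixed family of sequences $(v_1,\dots,v_K)$ of disjointly supported vectors in $\R^m$ with $\|v_k\|_\infty\le\beta\tau_{k-1}$. Suppose that, for each $k$, there are at most $e^{CH_k}$ distinct initial segments $(v_1,\dots,v_k)$. With probability $1-\mathcal O(n^{-4})$, for all $x\in T$ and all sequences in $\mathcal V$, with $\bar v=\sum_kv_k$,
\[
\Big|\sum_k\ip{v_k}{BR_{k-1}x}\Big|\lesssim g(\bar v)+\|\bar v\|_2\sum_kr_{k-1}(x)\sqrt{H_k/m}+\frac{\beta L^5}{\sqrt s}+\frac1n .
\]
\end{lemma}

\begin{proof}
For $v\in\R^m$, form $\hat v$ by replacing each nonzero entry $v_j$ by the least power of two that is at least $\max\{|v_j|,n^{-2}\}$. Put $a_l=\hat v_{l+1}+\dots+\hat v_K$. The law of $B^Ta_l$ depends only on the multiset of entries of $a_l$. These entries take $\mathcal O(L)$ values, so at most $(m+1)^{CL}\le e^{CN_0}$ multisets occur.

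Let $B'$ be an independent copy of $B$, with expectation $\E'$. For $0\le l\le K$ define
\[
\Psi_l=\E'\max_{z\in\mathcal P_l(x)}\Big[\sum_{k\le l}\ip{v_k}{B(z-\pi_{k-1}x)}+\ip{a_l}{B'z}\Big].
\]
Then $\Psi_K\ge\sum_k\ip{v_k}{BR_{k-1}x}$. Since $\kappa\le1$, we also have $\Psi_0\le g(a_0)\le2g(\bar v)+2/n$.

Fix $l\ge1$ and condition on the rows of $B$ outside $\supp v_l$. Set
\[
\Phi(\xi)=\E'\max_{z\in\mathcal P_{l-1}(x)}\Big[\sum_{k<l}\ip{v_k}{B(z-\pi_{k-1}x)}+\ip\xi{z-\pi_{l-1}x}+\ip{a_l}{B'z}\Big].
\]
The supports are disjoint, so $\Phi$ is now a fixed convex function. As the cells are nested, $\Psi_l\le\Phi(B^Tv_l)$. For the conditional expectations,
\[
\E\Phi(B^Tv_l)\le\E\Phi(B^T\hat v_l)=\Psi_{l-1}.
\]
The inequality holds because $v\mapsto\E\Phi(B^Tv)$ is convex and even in each coordinate in $\supp v_l$. The equality holds because $B^T\hat v_l+B'^Ta_l$ has the law of $B'^Ta_{l-1}$, and $\ip{B^T\hat v_l}{\pi_{l-1}x}$ has mean zero.

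Apply Lemma \ref{lem:conc} to $V=\mathcal P_{l-1}(x)-\pi_{l-1}x$, with $r=r_{l-1}(x)$, $\tau=\tau_{l-1}$ and $t=C'H_l$. Here $\gamma\le g(v_l)$ and $tU\lesssim\beta L^3/\sqrt s$. Using $\sqrt{tU\gamma}\le\gamma/L+LtU$, we get, with probability at least $1-e^{-C'H_l}$,
\[
\Phi(B^Tv_l)-\Psi_{l-1}\lesssim\|\bar v\|_2\,r_{l-1}(x)\sqrt{H_l/m}+g(v_l)/L+\beta L^4/\sqrt s .
\]
The event supplied by Lemma \ref{lem:conc} depends only on $\mathcal P_{l-1}(x)$, on $(v_1,\dots,v_l)$ and on the multiset of $a_l$. There are at most $e^{CH_l}$ such triples. For large $C'$, all these events hold for all $l$, except with probability $\sum_le^{-4N_l}\lesssim n^{-4}$. Now sum over $l$, using $g(v_l)\le g(\bar v)$ and $K\le2L$. The same argument for $-B$ gives the other sign.
\end{proof}

\subsection{Stopping the chain in each row}

Let $M$ be a large absolute integer, and put
\[
\theta_k(x)=C_1\Big(r_{k-1}(x)\sqrt{h_k/m}+h_k\tau_{k-1}/\sqrt s\Big),\qquad \Theta_k(x)=\sum_{l=k+1}^K\theta_l(x).
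\]
Since $N_{k-1}/m=2^{-h_k}$, inequality \eqref{eq:bern} lets us choose $C_1$, depending only on $M$, so that
\begin{equation}\label{eq:rowtail}
\P\big(|(Az)_j|>\theta_k(x)\big)\le\frac{N_{k-1}}{Mm}\qquad\text{for }z\in\{\Delta_kx,\,R_{k-1}x\}.
\end{equation}
By \eqref{eq:standing} and \eqref{eq:chain}, there is $b=C\sqrt\eps$ such that
\begin{equation}\label{eq:theta}
\sum_k\theta_k(x)\sqrt{N_k}\le b\qquad\text{for all }x\in T .
\end{equation}
Let $\mathcal W$ be the set of sequences $(v_1,\dots,v_K)$ of disjointly supported vectors with $|\supp v_k|\le5N_k$, $\|v_k\|_\infty\le\tau_{k-1}$ and $\|\bar v\|_2\le1$.

\begin{lemma}\label{lem:regular}
With probability $1-\mathcal O(n^{-4})$, the matrix $A$ is \emph{regular}, meaning that for all $x\in T$ and $1\le k<K$:
\begin{itemize}
\item[(P1)] at most $N_k$ rows $j$ have $|(A\Delta_kx)_j|>\theta_k(x)$;
\item[(P2)] at most $N_k$ rows $j$ have $|(A\pi_kx)_j|>Q_x(N_k/(Mm))+\theta_{k+1}(x)$;
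\item[(P3)] $\sum_j\min\{(Az)_j^2,1/N_k\}\lesssim1$ for $z\in\{\pi_kx,\Delta_kx\}$;
\item[(P4)] $|\sum_l\ip{v_l}{AR_{l-1}x}|\lesssim\sqrt\eps$ for all $(v_1,\dots,v_K)\in\mathcal W$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a cell of $\mathcal P_k$. For (P2) it suffices to consider a point $x$ of the cell that minimises $Q_x(N_k/(Mm))$. By \eqref{eq:rowtail} and $\pi_kx=x-R_kx$, a row exceeds the threshold in (P1), or that in (P2), with probability at most $2N_k/(Mm)$. The rows are independent, so each count exceeds $N_k$ with probability at most $(2e/M)^{N_k}$. For large $M$, a union bound over cells and levels proves (P1) and (P2).

The sum $X$ in (P3) has independent terms in $[0,1/N_k]$ and mean at most $16$. Hence $\E e^{N_kX}\le e^{32N_k}$, and the same union bound applies.

For (P4), let $\mathcal W_0\subseteq\mathcal W$ consist of the sequences whose entries are multiples of $1/(2\sqrt m)$. Rounding towards zero gives $\mathcal W\subseteq\mathcal W_0+\frac12\mathcal W$. So the supremum over $\mathcal W$ is at most twice that over $\mathcal W_0$. Put $q=\min\{m,\lfloor5N_l\rfloor\}$. Counting lattice points by volume, $v_l$ takes at most $\binom mq(C\sqrt{m/q})^q\le e^{Ch_lN_l}$ values in $\mathcal W_0$. Since $\sum_{l\le k}h_lN_l\lesssim h_kN_k$, Lemma \ref{lem:layers} applies to $A$ with $H_k=h_kN_k$ and $\beta=1$. Its bound is $\lesssim\sqrt\eps$, by $\kappa\le\sqrt\eps$, \eqref{eq:standing} and \eqref{eq:chain}.
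\end{proof}

For regular $A$ and $x\in T$, let $\sigma(j)$ be the first $k<K$ with $|(A\Delta_kx)_j|>\theta_k(x)$, or $K$ if there is none. By (P1), at most $2N_k$ rows have $\sigma\le k$; for $k=K$ this is trivial. Define
\begin{equation}\label{eq:stopped}
u_k=(A\Delta_kx)\one_{\sigma>k},\qquad y_k=u_1+\dots+u_k,\qquad y=y_K .
\end{equation}
Thus $y_0=u_K=0$, $\|u_k\|_\infty\le\theta_k(x)$ and $\|y-y_k\|_\infty\le\Theta_k(x)$. On $\{\sigma>k\}$ we have $y_k=A\pi_kx$. Given $A$, the vectors $u_1,\dots,u_k$ depend only on the cell $\mathcal P_k(x)$.

\begin{lemma}\label{lem:stopped}
Let $A$ be regular and $x\in T$.
\begin{itemize}
\item[(i)] $\|y\|_2\lesssim1$ and $g(y)\lesssim\eps$.
\item[(ii)] If $1\le k\le K$ and $|J|\le2N_k$, then $\sum_{j\in J}|(AR_{k-1}x)_j|\lesssim\sqrt{\eps N_k}$.
\item[(iii)] Let $\mu:[m]\to[K]$ satisfy $\mu\le\sigma$ and $|\{\mu\le k\}|\le4N_k$ for all $k$. The vector with entries $\rho_j=(AR_{\mu(j)-1}x)_j$ has $\|\rho\|_2\lesssim\sqrt\eps$.
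\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $y^*$ be the nonincreasing rearrangement of $|y|$. For $1\le k<K$, (P2) and the count of stopped rows show that at most $3N_k$ entries of $|y|$ exceed $Q_x(N_k/(Mm))+2\Theta_k(x)$. Therefore
\[
y^*_q\le Q_x\big(q/(6Mm)\big)+2\Theta_k(x)\qquad\text{if }3N_k<q\le6N_k .
\]
For $q\le6N_0$ we use $y_q^*\le\Theta_0(x)$. These ranges cover $[m]$. So $y^*\le p+e$, where $p_q=Q_x(q/(6Mm))$ and, by \eqref{eq:theta},
\[
\|e\|_2\lesssim\sum_{k=0}^{K-1}\Theta_k(x)\sqrt{N_k}\lesssim\sqrt\eps .
\]
Lemma \ref{lem:width}(ii) gives $\|p\|_2\lesssim1$ and $g(p)\lesssim\lambda$. Finally, $g(e)\le\kappa\|e\|_2\lesssim\eps$.

(ii) Apply (P4) with a single nonzero layer $v_k$, having entries $\pm(2N_k)^{-1/2}$ on $J$.

(iii) Choose a unit vector $v$ with $\ip v\rho=\|\rho\|_2$. Let $\nu(j)$ be the least $k\ge1$ such that $k=\mu(j)$ or $|v_j|>\tau_k$. Then $|\{\nu\le k\}|\le4N_k+2^k\le5N_k$, and so $(v\one_{\nu=k})_k\in\mathcal W$. Since $\mu\le\sigma$,
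\[
|\rho_j-(AR_{\nu(j)-1}x)_j|\le\sum_{\nu(j)\le k<\mu(j)}\theta_k(x).
\]
Hence (P4), Cauchy--Schwarz and \eqref{eq:theta} give $\|\rho\|_2\le C\sqrt\eps+\sum_k\theta_k(x)\sqrt{5N_k}\lesssim\sqrt\eps$.
\end{proof}

\subsection{The linear terms and the proof of the theorem}

The vectors $u_k$ have overlapping supports. We regroup them so that Lemma \ref{lem:layers} applies.

\begin{lemma}\label{lem:linear}
Fix a regular $A$. With probability $1-\mathcal O(Ln^{-4})$ over $B$, for all $x,x'\in T$ and $i\in\{0,1\}$, the vectors $u_k$ defined from $x$ in \eqref{eq:stopped} satisfy
\[
\Big|\sum_k\ip{u_k}{BR_{k-i}x'}\Big|\lesssim\eps .
\]
\end{lemma}

\begin{proof}
Put $t_k=b/\sqrt{N_k}\le b\tau_k/L$. By \eqref{eq:theta}, $\|u_k\|_\infty\le t_k$ and $\|y-y_k\|_\infty\le t_k$. Let $\ell(j)$ be the first $k$ with $|(y_k)_j|>2t_k$, or $K$ if there is none. Define
\[
d_k=y_k\one_{\ell>k},\qquad v_k^{0}=y_k\one_{\ell=k},\qquad v_k^{a}=u_k\one_{\ell=k-a}\quad(1\le a<K).
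\]
These vectors depend only on $\mathcal P_k(x)$. We have $d_0=d_K=0$ and $u_k=d_k-d_{k-1}+\sum_{a\ge0}v_k^a$. Summation by parts gives
\begin{equation}\label{eq:parts}
\sum_k\ip{u_k}{BR_{k-1}x'}=\sum_k\ip{d_k}{B\Delta_kx'}+\sum_{a=0}^{K-1}\sum_k\ip{v_k^a}{BR_{k-1}x'} .
\end{equation}

\emph{The first sum.} We have $\|d_k\|_\infty\le2t_k\lesssim N_k^{-1/2}$, and $|d_k|\le|A\pi_kx|$ outside a set of at most $2N_k$ rows. Thus (P3) gives $\|d_k\|_2\lesssim1$. It also gives $\|u_k\|_2\lesssim1$. Apply \eqref{eq:bern} with $t=CN_k$ to every pair of cells of $\mathcal P_k$. With probability $1-\mathcal O(n^{-4})$, for all $x,x'$,
\begin{equation}\label{eq:diag}
\sum_k\big(|\ip{d_k}{B\Delta_kx'}|+|\ip{u_k}{B\Delta_kx'}|\big)\lesssim\sum_k\Big(r_{k-1}(x')\sqrt{N_k/m}+\frac{bL}{\sqrt s}\Big)\lesssim\eps .
\end{equation}

\emph{The second sum.} For fixed $a$, the vectors $v_1^a,\dots,v_K^a$ have disjoint supports, and $\|v^a_k\|_\infty\le2t_{k-1}+t_k\le4t_k$. If $\ell(j)=l<K$, then
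\[
|y_j|\ge|(y_l)_j|-t_l\ge\max\{t_l,\,|(y_l)_j|/2\},
\]
where $y_j$ is the $j$th entry of $y$. Since $t_{l+a}=2^{-a/2}t_l$, it follows that $|\sum_kv_k^a|\le2^{1-a/2}|y|$. This also holds, trivially, on $\{\ell=K\}$.

For each $a$, apply Lemma \ref{lem:layers} with $H_k=N_k$ and $\beta=4b/L$ to the family of these sequences as $x$ ranges over $T$. By Lemma \ref{lem:stopped}(i) and \eqref{eq:chain},
\[
\Big|\sum_k\ip{v_k^a}{BR_{k-1}x'}\Big|\lesssim2^{-a/2}\eps+\frac{bL^4}{\sqrt s}+\frac1n .
\]
By \eqref{eq:standing}, the sum over $a<K$ is $\lesssim\eps$. With \eqref{eq:parts} and \eqref{eq:diag}, this proves the case $i=1$. The case $i=0$ differs from it by $\sum_k\ip{u_k}{B\Delta_kx'}$, which \eqref{eq:diag} bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
We first show, under the standing assumptions on $\eps$, that
\begin{equation}\label{eq:bilinear}
\E\sup_{x,x'\in T}|\ip{Ax}{Bx'}|\lesssim\eps .
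\end{equation}
With probability $1-\mathcal O(Ln^{-4})$, both matrices are regular and the conclusion of Lemma \ref{lem:linear} holds for $(A,B)$ and for $(B,A)$. The supremum is always at most $n^2$, so the exceptional event contributes $\mathcal O(\eta)$. We work on the good event.

Let $\sigma,u_k$ be defined from $(A,x)$, and $\sigma',u_k'$ from $(B,x')$. Put $\mu=\min\{\sigma,\sigma'\}$, $\rho_j=(AR_{\mu(j)-1}x)_j$ and $\rho'_j=(BR_{\mu(j)-1}x')_j$. Telescoping the products $(AR_kx)_j(BR_kx')_j$ gives
\[
(Ax)_j(Bx')_j=\sum_{k<\mu(j)}\big[(A\Delta_kx)_j(BR_{k-1}x')_j+(AR_kx)_j(B\Delta_kx')_j\big]+\rho_j\rho_j' .
\]
Summing over the rows,
\begin{align*}
\ip{Ax}{Bx'}={}&\sum_k\ip{u_k}{BR_{k-1}x'}+\sum_k\ip{u_k'}{AR_kx}+\ip\rho{\rho'}\\
&-\sum_{k<K}\ip{u_k\one_{\sigma'\le k}}{BR_{k-1}x'}-\sum_{k<K}\ip{u'_k\one_{\sigma\le k}}{AR_kx}.
\end{align*}
The first two terms are $\mathcal O(\eps)$ by Lemma \ref{lem:linear}, and so is the third by Lemma \ref{lem:stopped}(iii). By Lemma \ref{lem:stopped}(ii) and \eqref{eq:theta}, the last two are bounded in absolute value by
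\[
C\sum_k\big(\theta_k(x)+\theta_k(x')\big)\sqrt{\eps N_k}\lesssim\eps .
\]
This proves \eqref{eq:bilinear}.

For a general $T$, let $\delta=\lambda+\kappa^2+\eta$. If $\delta\le1$, apply \eqref{eq:bilinear} with $\eps=\delta$. If $\delta>1$, apply it with $\eps=1$ to $T/\sqrt\delta$, both of whose widths are at most $1$. In either case the left side of \eqref{eq:bilinear} is $\mathcal O(\delta)$ for $T$. Lemma \ref{lem:decouple} now bounds the contribution of $x'\in T$ to $D(T)$. Applied with $T'=\{z\}$, it bounds the contribution of $x'=z$ by $16\lambda$.
\end{proof}

\section{Necessity of the width conditions}

\begin{theorem}\label{thm:lower}
Assume \eqref{eq:eta}. For every $T$ in the unit ball, an $s$-hashing matrix satisfies $\kappa^2\lesssim Z(T)+\eta$ and $\lambda\lesssim D(T)+\eta$. Consequently,
\[
c\,(\lambda+\kappa^2+\eta)\le D(T)+\eta\le C\,(\lambda+\kappa^2+\eta).
\]
\end{theorem}

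\begin{proof}
Write $S_i$ for the $i$th column of $S$.

\emph{The width $\kappa$.} Fix a unit vector $y\in\R^m$. Let $\xi_i$ be $\ip y{S_i}$ rounded towards zero to a multiple of $1/n$, and put $a_i=\E[S_i\mid\xi_i]$. Choose $x\in T$, as a function of $\xi$, to maximise $|\ip\xi x|$. Given $\xi$, the columns are independent unit vectors. Hence
\[
\E\big[\|Sx\|_2^2-\|x\|_2^2\mid\xi\big]=\sum_{i\ne i'}x_ix_{i'}\ip{a_i}{a_{i'}}\ge\Big\langle y,\sum_ix_ia_i\Big\rangle^2-\max_i\|a_i\|_2^2 .
\]
Both $\ip y{a_i}$ and $\ip y{S_i}$ are within $1/n$ of $\xi_i$. So $|\ip y{\sum_ix_ia_i}|\ge\max_{x'\in T}|\ip y{Sx'}|-2/\sqrt n$.

For a unit vector $v$, conditioning on the support of $S_i$ shows that $\E e^{t\ip v{S_i}}\le e^{t^2/(2s)}$. By Jensen's inequality, $\|\E[S_i\mid F]\|_2^2\le2s^{-1}\log(1/\P(F))$ for every event $F$ of positive probability. Each $\xi_i$ takes at most $2n+1$ values. So, except with probability $3n^{-2}$, every $\xi_i$ takes a value of probability at least $n^{-4}$. As $\|a_i\|_2\le1$ always, we get $\E\max_i\|a_i\|_2^2\lesssim L/s$. Altogether,
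\[
\Big(\E\max_{x'\in T}|\ip y{Sx'}|\Big)^2\lesssim Z(T)+L/s .
\]
Lemma \ref{lem:compare} now gives $g(y)^2\lesssim Z(T)+\eta$.

\emph{The width $\lambda$.} Fix $z$ with $\|z\|_2\le1$ and $I\subseteq[n]$. Let $z_I$ agree with $z$ on $I$ and vanish elsewhere. Then
\[
\ip{Sz_I}{Sx}-\ip{z_I}x=\big[\ip{Sz_I}{Sx_I}-\ip{z_I}{x_I}\big]+\ip{Sz_I}{Sx_{I^c}} .
\]
Negating the columns outside $I$ preserves the law of $S$ and the bracket, and negates the last term. Therefore $\E\sup_x|\ip{Sz_I}{Sx_{I^c}}|\le D(T)$. The two factors use disjoint columns, so the second $S$ may be replaced by $S'$. Averaging over a uniformly random $I$ gives
\[
\E\sup_{x\in T}\Big|\sum_{i\ne i'}z_ix_{i'}\ip{S_i}{S'_{i'}}\Big|\le4D(T).
\]
The terms with $i=i'$ add at most $\E(\sum_iz_i^2\ip{S_i}{S_i'}^2)^{1/2}\le m^{-1/2}$. Two applications of Lemma \ref{lem:compare} yield $\E g(Az)\lesssim D(T)+\eta$.

The final claim follows from these bounds and Theorem \ref{thm:upper}.
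\end{proof}

\paragraph{Preserving lengths only}
Since $\lambda\le\kappa$, the theorems give $\kappa^2\lesssim Z(T)+\eta\lesssim\kappa+\kappa^2+\eta$. Along any sequence of problems with $\eta\to0$, the length distortion therefore tends to zero exactly when $\kappa$ does.

\paragraph{Comparison with earlier bounds}
Table \ref{tab:compare} lists the requirements for distortion $\mathcal O(\eps)$. The lower bounds on $m$ and $s$ in the last row do not involve $T$. All dependence on $T$ is in a condition that is also necessary.

\begin{table}[ht]
\centering\small
\caption{Requirements for hashing embeddings, up to absolute constants. Here $P$ stands for polylogarithmic factors in $n$.}\label{tab:compare}
\begin{tabular}{|l|l|c|c|l|}
\hline
Result & Set & $m$ & $s$ & Further condition\\ \hline
\cite{CFS}, fixed $\eps$ & subspace & $d$ & $1$ & coherence $\mathcal O(1/d)$\\ \hline
\cite{Heidary}, block model & subspace & $d/\eps^2$ & $(\log d)/\eps$ & none\\ \hline
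\cite{BDN} & any & $P\,(w(T)^2+1)/\eps^2$ & $P/\eps^2$ & $P\,\kappa_{\rm BDN}\le\eps$\\ \hline
Theorems \ref{thm:upper}, \ref{thm:lower} & any & $L^2/\eps^2$ & $L^{10}/\eps$ & $\lambda+\kappa^2\lesssim\eps$\\ \hline
\end{tabular}
\end{table}

\section{Structured sets and constrained least squares}

Theorem \ref{thm:upper} reduces an embedding problem to an estimate for $g$. The coherence of a subspace is the largest $l_\infty$ norm of its unit vectors.

\begin{theorem}\label{thm:apps}
Let $0<\eps\le1$ and $s\le m\le n$. Then $D(T)\lesssim\eps$ whenever
\[
m\ge(a^2+L^2)/\eps^2,\qquad s\ge(b^2+L^{10})/\eps,
\]
in each of the following cases.
\begin{itemize}
\item[(i)] $T$ is the set of unit vectors in a union of $N$ subspaces of dimension at most $d$ and coherence at most $\mu$, with $a^2=d+\log(2N)$ and $b=\mu\log(2N)$.
\item[(ii)] $T\subseteq\{Xv:\|v\|_1\le\rho\}$, where the $d$ columns of $X$ are unit vectors with entries of modulus at most $\mu$, with $a^2=\rho^2\log(2d)$ and $b=\rho\mu\log(2d)$.
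\item[(iii)] $n=d^2$ and $T$ is the set of $d\times d$ matrices of rank at most $r$ and Frobenius norm one, with $a^2=rd$ and $b^2=rL^2$.
\item[(iv)] $T$ is arbitrary, with $a=b=w(T)$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\|z\|_2\le1$. Given the support of $A$, each $(Az)_j$ is a Rademacher sum of variance at most $1/s$. So $\E\|Az\|_\infty\lesssim\sqrt{L/s}$. Consequently, a bound
\begin{equation}\label{eq:ab}
g(y)\lesssim a\|y\|_2/\sqrt m+b\|y\|_\infty/\sqrt s\qquad\text{for all }y
\end{equation}
implies $\kappa^2\lesssim a^2/m+b^2/s\lesssim\eps$ and $\lambda\lesssim a/\sqrt m+b\sqrt L/s\lesssim\eps$. In cases (i)--(iii) it therefore suffices to verify \eqref{eq:ab}.

(i) The projection of $B^Ty$ onto one subspace has expected norm at most $\sqrt{d/m}\,\|y\|_2$. Apply Lemma \ref{lem:conc} to finite subsets of its unit sphere, with $r=1$ and $\tau=\mu$, and use $\sqrt{tU\gamma}\le tU+\gamma$. A union bound over the $N$ subspaces and integration of the tail give \eqref{eq:ab}.

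(ii) Here $g(y)\le\rho\,\E\max_l|\ip y{BX_l}|$, where $X_l$ are the columns of $X$. Apply (i) to the $d$ lines that they span.

(iii) View $B^Ty$ as a $d\times d$ matrix $\Xi$ with independent, identically distributed, symmetric entries. Then $g(y)\le\sqrt r\,\E\|\Xi\|$, where $\|\Xi\|$ is the operator norm. By Seginer's theorem \cite{Seginer}, $\E\|\Xi\|$ is at most a constant times the expected largest Euclidean norm of a row or column. Bound this by (i), applied to $2d$ coordinate subspaces with $\mu=1$.

(iv) Condition on the support of $B$ and replace its signs by Gaussians, at the cost of a constant factor. The contraction principle gives $g(y)\lesssim w(T)\,\E\max_i\sigma_i$, where $\sigma_i^2=\sum_jy_j^2B_{ji}^2\le\|y\|_2^2/s$. Hence $\kappa^2\lesssim w(T)^2/s\le\eps$. Chernoff's bound gives $\E\max_i\sigma_i^2\lesssim\|y\|_2^2/m+L\|y\|_\infty^2/s$. Hence $\lambda\lesssim w(T)/\sqrt m+w(T)L/s\lesssim\eps$.
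\end{proof}

In (iii), $L^2\lesssim d$, so the number of rows is $\mathcal O(rd/\eps^2)$. This is the order that dense Gaussian measurements require for the restricted isometry property on rank-$r$ matrices.

\paragraph{Constrained least squares}
Let $x_*$ minimise $\|Xx-f\|_2$, and $x_s$ minimise $\|S(Xx-f)\|_2$, over a convex set $\mathcal C$. Let $T$ consist of the normalised nonzero vectors in $X(\mathcal C-x_*)$. Put $e=X(x_s-x_*)$ and $r_*=Xx_*-f$. As in \cite{PW}, the optimality conditions $\ip{r_*}e\ge0$ and $\ip{S(r_*+e)}{Se}\le0$ give
\[
\|Se\|_2^2\le\ip{r_*}e-\ip{Sr_*}{Se}.
\]
Take $z$ in Definition \ref{def:dist} to be a unit vector parallel to $r_*$. If $D(T)\le1/20$, Markov's inequality shows that $\|e\|_2\le20D(T)\|r_*\|_2$ with probability at least $9/10$. Theorem \ref{thm:upper} thus gives a sketching guarantee for every convex constraint. For an $l_1$ constraint, Theorem \ref{thm:apps}(ii) applies with $\rho$ the largest ratio $\|v\|_1/\|Xv\|_2$ over $v\in\mathcal C-x_*$ with $Xv\ne0$, when this is finite.

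\appendix
\section{Proofs of the results in Section 2}

We use twice that a binomial variable with integer mean is at least its mean with probability at least $1/2$.

\begin{proof}[Proof of Lemma \ref{lem:compare}]
For each column $i$, draw a uniformly random ordering of the rows, a sign for each row, and $d_i\sim\operatorname{Bin}(m,s/m)$, all independently. Let $S$ use the first $s$ rows in this ordering and $B$ the first $d_i$. Then $\E[B\mid S]=\alpha S$, where $\alpha=\E\min\{d_1,s\}/s\ge1/2$. Jensen's inequality gives the first claim.

Conversely, $\E[S\mid B]$ is obtained by multiplying column $i$ of $B$ by $\min\{1,s/d_i\}\ge\frac12\one_{d_i\le2s}$. Given their supports, the columns are independent and symmetric. Jensen's inequality and the contraction principle give $\E F(B\operatorname{diag}(\one_{d_i\le2s}))\le2\,\E F(S)$. Some $d_i$ exceeds $2s$ with probability at most $ne^{-s/3}\le n^{-11}$, and $F(B)\le fn$ always.
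\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:decouple}]
This is the usual decoupling argument. The columns of $S$ have unit norm, so for a uniformly random $I\subseteq[n]$,
\[
\ip{Sx}{Sx'}-\ip x{x'}=4\,\E_I\ip{Sx_I}{Sx'_{I^c}} .
\]
For fixed $I$, the process $\ip{Sx_I}{Sx'_{I^c}}$ has the law of $\ip{Sx_I}{S'x'_{I^c}}$. The latter is the conditional expectation of $\ip{Sx}{S'x'}$ given the columns of $S$ in $I$ and those of $S'$ outside $I$. Apply Jensen's inequality, and then Lemma \ref{lem:compare} to each matrix.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:width}]
(i) Let $\one$ denote a vector of ones and take $z=\one/\sqrt n$. The variable $(Az)_j$ has second moment $1/m$ and fourth moment at most $3/m^2+1/(nms)\le4/m^2$. By H\"older's inequality, $\E|(Az)_j|\ge1/(2\sqrt m)$. Jensen's inequality and Lemma \ref{lem:compare} give
\[
4\sqrt m\,\lambda\ge2g(\one)\ge\E\sup_{x\in T}|\ip\zeta x|,\qquad\zeta=S^T\one .
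\]
Each $\zeta_i$ is $s^{-1/2}$ times a sum of $s$ independent signs. So $\P(\zeta_i>ct)\ge ce^{-t^2/c}$ for $0<t\le\sqrt s$ \cite{MS}. Hence $G_i'=G_i\one_{|G_i|\le\sqrt s}$ satisfies $\P(|G_i'|>t)\le C\,\P(C|\zeta_i|>t)$ for all $t>0$. For independent symmetric coordinates, such tail domination implies $\E\sup_x|\ip{G'}x|\lesssim\E\sup_x|\ip\zeta x|$ \cite[Lemma 4.6]{LT}. Finally, $\E\|G-G'\|_2\lesssim\sqrt n\,e^{-s/8}\le1$.

(ii) Take $M$ independent copies of $Ax$. Let $Y$ list the $m$ largest moduli of their $Mm$ entries, in nonincreasing order. Each entry has modulus at least $p_q$ with probability at least $q/(Mm)$. So $\P(Y_q\ge p_q)\ge1/2$, and $\E Y\ge p/2$. Also $Y$ is a sum of $M$ vectors, each consisting of some of the moduli from one copy. Thus $f(p)\le2\,\E f(Y)\le2M\,\E f(Ax)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:conc}]
We use two facts about a function $Y$ of independent variables \cite[Theorem 2 and Corollary 1]{BBLM}.
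\begin{itemize}
\item Let $Y^{(e)}$ be obtained by resampling variable $e$. Let $\Sigma$ be the sum over $e$ of the expectations of $(Y-Y^{(e)})_+^2$ over the resampled variable. Then $\|(Y-\E Y)_+\|_{L_t}\lesssim(t\|\Sigma\|_{L_{t/2}})^{1/2}$ for $t\ge2$.
\item Suppose that $Y_e$ does not depend on variable $e$, that $0\le Y-Y_e\le1$, and that $\sum_e(Y-Y_e)\le Y$. Then $\|Y\|_{L_t}\le\E Y+t$ for $t\ge1$.
\end{itemize}
Let $Y=\Phi(B^Tv)$. At every point $\Phi$ has a subgradient in the convex hull of $V$, namely the $\E'$-average of a maximiser. Since $\E B_{ji}=0$ and $\E B_{ji}^2=1/m$, convexity gives
\[
\Sigma\le W+r^2\|v\|_2^2/m,\qquad W=\max_{x\in V}\sum_{j,i}(v_jB_{ji}x_i)^2 .
\]
We may assume $U>0$. Each term in $W$ is at most $U^2$, so the second fact applies to $W/U^2$ and gives $\|W\|_{L_t}\le\E W+tU^2$. The square function is $2U$-Lipschitz on $[-U,U]$. Symmetrisation, the contraction inequality for Rademacher processes \cite[Theorem 4.12 and its proof]{LT} and the symmetry of the entries of $B$ give $\E W\le r^2\|v\|_2^2/m+4U\gamma$. The first fact and Markov's inequality complete the proof.
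\end{proof}

\end{document}
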